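\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ques}[prop]{Question}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\CP{{\mathbb C}P}
\def\s{{\mathfrak s}}
\def\HH{{\mathcal H}}
\def\inter{\mathop{\rm int}}

\begin{document}
\title{Exotic copies of arbitrary proper 2-knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected, oriented, noncompact surface properly embedded in $\R^4$ is topologically isotopic to a continuum of smooth surfaces, no two of which are smoothly isotopic. No hypothesis is placed on the genus, the ends, the knot group or the number of local maxima. This answers a question of Gompf. A similar statement holds in any fixed smoothing of any oriented 4-manifold with one end. The surfaces are distinguished by a set of primes, defined using Seiberg--Witten invariants, and every set of primes is realized in every topological knot type.
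\end{abstract}
\maketitle

\section{Introduction}

A noncompact surface in 4-space can be smoothly knotted in ways that cannot be seen topologically. Gompf \cite{G} studied this phenomenon in depth for the plane, and found several uncountable families of smooth planes in $\R^4$ that are topologically standard. It is natural to ask whether the plane is special. Question~6.6 of \cite{G} asks whether the interior of every compact surface in $B^4$ lies in an uncountable family of topologically isotopic, smoothly distinct surfaces, and more broadly, which noncompact surfaces lie in infinite or uncountable families of this kind. We show that they all do.

The method of \cite{G} is to end sum the given surface with exotic planes and examine the double branched cover. This gives infinitely many copies when the cover embeds in a compact spin manifold, and uncountably many when it embeds in a closed, simply connected, definite one \cite[Theorem~4.2]{G}. Other particular surfaces have been treated using Stein structures (\cite[Section~6]{G} and Hayden \cite{H}), Khovanov homology (Teng \cite{Te}) and Floer homology (Eli \cite{Eli}). A general surface presents two difficulties. If it has infinite genus, it may absorb whatever is summed onto it. If it requires infinitely many local maxima, its exterior may require infinitely many 3-handles, so it need not be homeomorphic to a Stein surface.

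We say that a surface $F\subset X$ {\em approaches every end} if it meets each unbounded component of the complement of each compact subset of $X$. This is automatic for noncompact, properly embedded surfaces when $X$ has one end.

\begin{thm}\label{main}
Let $X$ be a connected, oriented, smooth 4-manifold without boundary, and let $F\subset X$ be a connected, oriented, noncompact, properly embedded surface that approaches every end. Then there is a continuum of smooth surfaces $F'\subset X$ for which the pairs $(X,F')$ are homeomorphic to $(X,F)$ but mutually nondiffeomorphic. When $X=\R^4$, these surfaces are topologically ambiently isotopic to $F$.
\end{thm}

\noindent The smooth structure on $X$ is arbitrary but fixed. The given surface need only be locally flat, since it can then be smoothed \cite[Proposition~3.7]{G}.

To define our invariant, let $E(F)$ be the exterior of $F$, with boundary $F\times S^1$. A {\em patch} is a solid torus $D\times S^1\subset\partial E(F)$, where $D\subset F$ is a disk. Let $k\subset D\times S^1$ be the $n$-fold iterated, positive, untwisted Whitehead double of the core, for an integer $n$ to be fixed in Lemma~\ref{plane}. A {\em marker} consists of a 0-framed 2-handle attached along $k$ and a $-2$-framed 2-handle attached along a meridian of $k$. Let $\hat E(F)$ be the interior of the manifold obtained by attaching markers to two disjoint patches. Since $F$ is connected, the choice of patches does not matter.

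\begin{de}
For a prime $p$, the surface $F$ is {\em $p$-tight} if every compact subset of $\hat E(F)$ has a neighborhood that embeds in a closed 4-manifold with $b_+\ge2$ whose Seiberg--Witten invariant is not identically zero mod $p$.
\end{de}

\begin{thm}\label{primes}
For $(X,F)$ as in Theorem~\ref{main} and any set $S$ of primes, there is a smooth surface $F_S\subset X$, with $(X,F_S)$ homeomorphic to $(X,F)$ preserving both orientations, that is $p$-tight if and only if $p\notin S$.
\end{thm}

\noindent Theorem~\ref{main} follows, since a pair has only four orientations, and an orientation-preserving homeomorphism of $\R^4$ is isotopic to the identity (see \cite[Section~1]{G}). Note that $p$-tightness passes to open subpairs. Thus, $(X,F_S)$ can only embed as an oriented open subpair of $(X,F_T)$ if $S\subset T$. In particular, every topological knot type in $\R^4$ contains a continuum of surfaces that are incomparable in the order studied in \cite[Theorem~1.6]{G}.

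The proof has three parts, which follow the preliminaries of Section~\ref{Tools}. In Section~\ref{Primes}, we find a compact subset of the exterior of one of Gompf's exotic planes that obstructs $p$-tightness. Summing with these planes destroys tightness at the primes of $S$, and the problem is to create it at all other primes. In Section~\ref{Models}, we show that the exterior of any surface embeds in a symplectic manifold once some planar surfaces are deleted from it. In Section~\ref{Return}, we put back what was deleted, but push fingers of the surface through it. Casson handles keep the fingers from being smoothly withdrawn, without changing the smooth structure of $X$. Section~\ref{Questions} lists some remaining questions. Manifolds are smooth and oriented unless we say otherwise, and codimension-0 embeddings preserve orientation. Infinite families of subsets are always chosen to be locally finite.

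\section{Basic tools}\label{Tools}

\subsection{Casson handles}
We need the following results of Freedman \cite{F} and Quinn \cite{Q}, in the form given in \cite[Sections~2.4 and~2.5]{G}.
\begin{itemize}
\item[(C1)] Every Casson handle is homeomorphic to an open 2-handle rel its attaching region, and its interior is diffeomorphic to $\R^4$.
\item[(C2)] A properly embedded, locally flat disk that is smooth near its boundary is topologically isotopic rel boundary, within any neighborhood, to a disk that is smooth except at one point. This point can be placed in the interior or on the boundary.
\item[(C3)] The Casson handle with one double point at each stage, all of the same sign, embeds in a 2-handle so that its first $n$ stages form the exterior of the $n$-fold Whitehead double of the cocore. Its topological core is topologically ambiently isotopic to the core of the 2-handle.
\end{itemize}

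Choose finitely many disjoint disks in the core of a 2-handle, and replace the subhandles lying over them by Casson handles. We call the result a {\em Casson cap}. The next observation is the mechanism behind the explicit planes of \cite[Section~5]{G}.

\begin{lem}\label{cap}
Attach a standard canceling pair of 1- and 2-handles along a 3-ball in the boundary of a 4-manifold, and replace the 2-handle by a Casson cap. The new interior is diffeomorphic to the old one, by a map that is the identity away from the ball and the new handles.
\end{lem}

\begin{proof}
A collar of the ball, the 1-handle and the unchanged part of the 2-handle form a 1-handlebody. The Casson handles are attached along standard curves representing a free basis of its fundamental group. Thus, we have end summed with the interiors of these Casson handles, which are copies of $\R^4$ by (C1).
\end{proof}

Deleting disjoint, smooth, properly embedded rays from an open manifold does not change its diffeomorphism type, as one sees in their tubular neighborhoods. Taking the product with $\R$ shows the same for half-planes $\R\times[0,\infty)$.

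\subsection{Convex boundaries}
A compact boundary component of a symplectic 4-manifold $(N,\omega)$ will be called {\em convex} if it is equipped with a positive contact structure on which $\omega$ is positive. (This is often called weak convexity.) We use two theorems of Eliashberg \cite[Theorems~1.1 and~1.3]{E04}.
\begin{itemize}
\item[(E1)] Attach a 2-handle with the page framing to the connected binding of an open book supporting a convex boundary component. Then $\omega$ extends symplectically over the cobordism, positively on the fibers of the resulting surface bundle.
\item[(E2)] A compact symplectic 4-manifold with convex, possibly disconnected boundary embeds symplectically in a closed one.
\end{itemize}

The {\em twisting} of a framed Legendrian knot is its contact framing minus the given framing. A {\em Weinstein handle} \cite{W} is a 0-handle, a 1-handle, or a 2-handle attached along a framed Legendrian knot with twisting $1$. Recall that stabilization lowers the twisting by 1 and changes the rotation number by either of $\pm1$.

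\begin{lem}\label{handles}
(a) Let $C$ be a cobordism made by attaching finitely many Weinstein handles to convex boundary components of $(N,\omega)$. Any class in $H^2(C;\R)$ extending $[\omega]$ is represented by a symplectic extension of $\omega$ with convex boundary.

(b) Let $\Pi$ be a compact, connected planar surface. Attach $\Pi\times D^2$ along $\partial\Pi\times D^2$ to a framed Legendrian link whose twistings have sum at least $\chi(\Pi)$. Then the attachment can be made by Weinstein handles.

(c) Along any framed knot, some Casson handle can be attached by an infinite sequence of Weinstein handles.
\end{lem}

\begin{proof}
For (a), let $\lambda$ be the Liouville form of $C$ and let $\zeta$ be a closed extension of $\omega$ in the given class. For large $t$, the form $\zeta+t\,d\lambda$ has the required properties, and it is joined to $\omega$ across a collar by \cite[Lemma~2.1]{E04}. For (b), suppose $\Pi$ has $m$ boundary circles. Then $\Pi\times D^2$ consists of $m-1$ 1-handles and a 2-handle attached along the connected sum of the $m$ knots. Each Legendrian connected sum adds 1 to the total twisting, giving at least $(2-m)+(m-1)=1$, and we stabilize away any excess. Part (c) is Gompf's construction \cite{G98}: Each positive double point in a kinky handle raises the available twisting by 2, so we use enough of these at each stage.
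\end{proof}

\subsection{Corks}
Akbulut and Matveyev \cite{AM2} used corks to correct the framings of 2-handles. We need a version in which the cork encloses the smooth core.

\begin{lem}\label{cork}
Let $h=D^2\times D^2$ be a 2-handle attached along any framed knot in a contact 3-manifold, and let $h_0=D^2\times\frac12D^2$. There is a compact manifold $K$ with $h_0\subset K\subset h$, meeting $\partial h$ in the attaching region of $h_0$, and a contractible manifold $K'$ with the same boundary, such that $K'$ can be attached in place of $K$ by Weinstein handles.
\end{lem}

\begin{proof}
The Akbulut cork $W$ is made from $S^1\times B^3$ by attaching a 2-handle along a curve homotopic to the generator. It has a Stein structure and a boundary involution that carries the belt circle of the 2-handle to a Legendrian knot with twisting 0 relative to the Seifert framing \cite{AM1}. Let $(K,c)$ be the pairwise boundary sum of $m$ copies of $W$ and its cocore. Let $K'$ be the same manifold, with its boundary identified with $\partial K$ using the involutions. In $\partial K'$, the knot $\partial c$ is Legendrian with twisting $m-1$. Attaching $K'$ along a neighborhood of $\partial c$ amounts to joining this knot to the given one by a thickened annulus. For large $m$, Lemma~\ref{handles}(b) applies.

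In $W\times I$, the handles cancel geometrically, since homotopic circles in a 4-manifold are isotopic. Hence, the double of $(K,c)$ is $S^4$ with an unknotted 2-sphere. Delete a tubular neighborhood of the second copy of $c$. What remains is a 4-ball containing $K$, in which $c$ is a standard disk. Identify this ball with $h$, and a tubular neighborhood of $c$ with $h_0$.
\end{proof}

\subsection{Seiberg--Witten invariants}
For closed $M$ with $b_+\ge2$, let $SW_M(\s)\in\Z$ be the usual count when the moduli space of the spin$^c$ structure $\s$ has dimension 0, and zero otherwise.
\begin{itemize}
\item[(S1)] If $(M,\omega)$ is symplectic with canonical structure $\s_\omega$, then $SW_M(\s_\omega)=\pm1$, and $SW_M(\s_\omega+e)=0$ whenever $e\ne0$ and $e\cdot[\omega]=0$ (Taubes \cite{Ta}).
\item[(S2)] If $M$ contains an embedded sphere of square 0 that is nontrivial in rational homology, then $SW_M=0$ (Fintushel--Stern \cite{FS}).
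\item[(S3)] Let $M'$ be compact with boundary $T^3$ and $b_+\ge2$, and fix a spin$^c$ structure on it. For a primitive $\gamma\in H_1(T^3)$, glue in $T^2\times D^2$ so as to kill $\gamma$, and sum the invariants of all extensions of the structure. Up to an overall sign, the result is a linear function of $\gamma$ (Morgan--Mrowka--Szab\'o \cite{MMS}).
\end{itemize}
In (S3), any two extensions differ by a multiple of the class dual to the core torus.

\section{An obstruction for each prime}\label{Primes}

We start from a plane of the kind constructed for \cite[Theorem~1.3]{G}.

\begin{lem}\label{plane}
For some $n\ge1$, there is a smooth, topologically standard plane $P\subset\R^4$ such that $k$ bounds a smooth disk $\Delta\subset E(P)$, inducing the 0-framing.
\end{lem}

\begin{proof}
Write $S^4=B_1\cup B_2$, and view $B_1$ as a 2-handle containing the Casson handle of (C3). By (C2), the latter has a topological core that is smooth except at an interior point. This core is compact, so it misses the $n$-fold doubled cocore for some $n$. Cap it with the standard disk $D\subset B_2$, and delete the singular point from $S^4$. By (C3), we obtain a topologically standard plane $P$. The exterior of $D$ in $B_2$ is a collar of the patch $D\times S^1$, and we extend the doubled cocore across this collar to get $\Delta$. Choose the sign in (C3) so that the clasps are positive in $\partial E(P)$. The framing is 0 since $H_2(E(P))=0$.
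\end{proof}

A collar of the patch is a copy of $S^1\times B^3$. Give it the standard $S^1$-invariant Stein structure. Its boundary contains a torus foliated by Legendrian circles $S^1\times\{z\}$. These have twisting 0 and rotation number 0, measured by the invariant framing and an invariant trivialization of the determinant line bundle. The disk $\Delta$ leaves the collar along a copy of $k$ (which appears mirrored from this side). Realize this by a Legendrian knot near one of the above circles, with rotation number 0. Its twisting is then odd, and after stabilizing we can write it as $1-2g$ with $g\ge1$.

Let $T=S^1\times O\subset S^1\times B^3$ be a standard torus in a small 4-ball in $E(P)$, where $O$ is an unknot. Let $m,\ell$ be the meridian and longitude of $O$. Isotope $T$ by $g$ finger moves so that it meets $\Delta$ in $2g$ points, and let $\Theta_0$ be a regular neighborhood of the union of the patch, $\Delta$ and $T$. For $s\in\Z$, obtain $\Theta_s$ by removing a tubular neighborhood of $T$ and refilling so as to kill $m+s\ell$. Obtain $\Theta_\infty$ by killing $\ell$. We refer to the central torus of the new $T^2\times D^2$ as the {\em core torus}.

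\begin{de}
An {\em $s$-gadget} for a surface $F$ is a copy of $\Theta_s$ in $E(F)$, meeting $\partial E(F)$ in its patch, such that $H_2(\Theta_s)\to H_2(E(F))$ is zero.
\end{de}

\begin{lem}\label{gadget}
(a) The plane $P$ has an $s$-gadget for each $s\in\Z$.

(b) The manifold $\Theta_\infty$ is made from $S^1\times B^3$ by Weinstein handles, with $c_1=0$. Its first homology is free, and its second homology is carried by the exterior of the core torus.
\end{lem}

\begin{proof}
Since $1/s$-surgery on an unknot does not change $B^3$ rel boundary, the surgery on $T$ does not change the pair $(\R^4,P)$. This proves (a). For (b), identify the new $T^2\times D^2$ with the cotangent disk bundle of $T^2$, with $\ell$ the fiber circle. The $2g$ meridians $m$ cut out by $\Delta$ can then be taken to be parallel Legendrian circles with twisting and rotation number 0. The punctured $\Delta$ is a planar surface of Euler characteristic $1-2g$ joining these to $k$, so Lemma~\ref{handles}(b) applies with no stabilization, and $c_1=0$. Half of the meridians have each orientation, so the last 2-handle is attached along a nullhomologous curve. Thus, $H_1$ is free, and $H_2$ is generated by a parallel copy of the core torus and the class obtained by tubing the punctures in pairs and adding a Seifert surface of $k$.
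\end{proof}

\begin{prop}\label{upper}
A surface with a $p$-gadget is not $p$-tight.
\end{prop}

\begin{proof}
Place one marker on the patch of the gadget. Let $Q\subset\hat E(F)$ be a compact set containing the core of that marker, the gadget (slightly shrunk) and a nullhomology of the core torus. Suppose $Q\subset M$. Refill the torus to obtain $M_0$ and $M_\infty$. In $M_0$, the disk $\Delta$ and the core of the 0-framed handle form a sphere of square 0, which meets the $-2$-sphere of the marker once. So $SW_{M_0}=0$ by (S2). Since the core torus is nullhomologous in $M$, a spin$^c$ structure on $M$ is determined by its restriction to the exterior of the torus. By (S3), each $SW_M(\s)$ is then $\pm p$ times a sum of invariants of $M_\infty$.
\end{proof}

The rest of the paper is devoted to the following theorem. A subscript $\infty$ will indicate that every gadget has been replaced by $\Theta_\infty$.

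\begin{thm}\label{tighten}
Let $(X,F_0)$ satisfy the hypotheses of Theorem~\ref{main}, and suppose $F_0$ has a locally finite (possibly empty) family of disjoint gadgets. Then there is a smooth surface $F'\subset X$ and a homeomorphism $(X,F_0)\to(X,F')$ that preserves orientations and is a diffeomorphism near the gadgets and the disks under their patches, with the following property. Every compact, codimension-0 submanifold of $\hat E(F')_\infty$ embeds in a closed symplectic manifold so that the core tori it contains have zero symplectic area.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{primes}]
For each $p\in S$, end sum $(X,F)$ with a copy of $(\R^4,P)$, along rays avoiding a $p$-gadget in that copy. This changes neither the diffeomorphism type of $X$ nor the homeomorphism type of the pair. Let $F_S$ be the result of applying Theorem~\ref{tighten}. By Proposition~\ref{upper}, $F_S$ is not $p$-tight for $p\in S$.

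Now fix $q\notin S$ and a compact $Q\subset\hat E(F_S)$. Changing any one gadget to $\Theta_0$ creates a sphere as in the previous proof, where we now carry $k$ through a collar of $\partial E(F_S)$ to reach a marker. This sphere misses the other core tori. Enlarge $Q$ so that it contains the homology of both markers, and the tori and spheres associated to finitely many primes $p_1,\dots,p_r\in S$, while missing the remaining tori. Embed $Q_\infty$ in $(M,\omega)$ by Theorem~\ref{tighten}. The markers guarantee that the exterior of the $r$ tori has $b_+\ge2$.

For each way of refilling these tori, sum the Seiberg--Witten invariants of all structures that agree with $\s_\omega$ on their exterior. The sum for $M$ itself is $\pm1$ by (S1). The sum vanishes whenever some torus has the 0-filling, by (S2). Applying (S3) to each torus in turn, as in Fintushel--Park--Stern \cite{FPS}, we see that the fillings $p_1,\dots,p_r$ give the sum $\pm p_1\cdots p_r$. The corresponding closed manifold contains $Q$, and one of its invariants is nonzero mod $q$.
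\end{proof}

\section{Symplectic models}\label{Models}

We first show that compact 4-manifolds become symplectic after a stable change of smooth structure, and then apply this to $E(F_0)_\infty$ one piece at a time. A related result for closed manifolds, with maps of positive degree in place of stable diffeomorphisms, is due to Fine and Panov \cite{FP}.

\subsection{Open books}
We use Giroux's correspondence \cite{Gi} (see also \cite{Et}). Every contact structure is supported by an open book. A given Legendrian link can be assumed to lie on a page, with each component homologically essential there and with the page framing equal to the contact framing. Positive Hopf plumbings preserve all of this. An open book determines a spin$^c$ structure through its plane field, which is tangent to the pages away from the binding and transverse to the binding. Reversing the ambient orientation changes this structure at most by conjugation, since the binding is nullhomologous. By Giroux--Goodman \cite{GG}, two open books with the same spin$^c$ structure become isotopic after Hopf plumbings of both signs.

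\begin{lem}\label{binding}
Let $\mu$ be a (possibly empty) link on a page of an open book. After positive Hopf plumbings, we can assume that the binding is connected and nullhomotopic in the complement of $\mu$, and that the page has genus at least 2.
\end{lem}

\begin{proof}
First arrange for the page $P$ to have connected boundary and positive genus. Push $\mu$ slightly below $P$. Then plumb, on the upper side, along disjoint arcs that cut $P$ into a disk. The new page lies in $P\times[0,1]$ and is the double of $P$ with a disk removed. Its projection to $P$ is homotopic to the fold map, which extends over the missing disk.
\end{proof}

The next lemma is essentially due to Etnyre and Fuller \cite[Section~5]{EF}.

\begin{lem}\label{achiral}
Let $W$ be a compact, connected 4-manifold built from handles of index at most 2. Suppose the spin$^c$ structure of an open book on $\partial W$ extends over $W$. After Hopf plumbings, the open book is the boundary of an achiral Lefschetz fibration $W\to D^2$ whose vanishing cycles are homologically essential in the fiber. This remains true after further plumbings.
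\end{lem}

\begin{proof}
By Harer's theorem (see \cite{EF}), $W$ has an achiral Lefschetz fibration over $D^2$ whose fiber $P$ has nonempty boundary. Any plumbing of its boundary open book extends to a stabilization of the fibration. The tangent planes to the fibers determine a spin$^c$ structure $\s$ on $W$, extending that of the open book. Fix a trivialization of $TP$. The relative Chern class of $\s$ in $H^2(W,P\times D^2)$ takes, on the 2-handle attached to a vanishing cycle $c$, the value given by the rotation number of $c$.

Plumb one positive and one negative Hopf band along trivial arcs, and extend the trivialization so that their cores have rotation number 0. Band sum $c$ in the page with both cores, from the same side of $c$. The cores are split unknots with page framings $-1$ and $+1$, so the framed link defining $W$ is unchanged. The rotation number of $c$ changes by $\pm2$, according to the side used. Since $H^2(W,P\times D^2)$ is free, $\s$ changes by $\pm$ the cocycle dual to this handle. After one such move, $c$ is homologically essential, so both of its sides can be joined to $\partial P$ and both signs are available. These cocycles generate $H^2(W)$, so we can realize any $\s$. Now apply Giroux--Goodman.
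\end{proof}

\subsection{Compact pieces}

\begin{thm}\label{model}
Let $W$ be a compact, connected 4-manifold with nonempty boundary, glued along all of $\partial W$ to convex boundary components of $(N,\omega)$. Suppose that the canonical spin$^c$ structure along $\partial W$ extends over $W$, and that $[\omega]=-c_1$ in $H^2(\partial W;\R)$. Then there is a compact $W'$ with the same boundary, over which $\omega$ extends symplectically, and a diffeomorphism rel boundary
$$W'\#A'\approx W\#A,$$
where $A$ and $A'$ are connected sums of copies of $\CP^2$ and $\overline{\CP^2}$.
\end{thm}

\begin{proof}
We may take $N$ to be a collar of $\partial W$. Build $W$ on $N$ without 0-handles, and transfer its 1-handles to $N$ as Weinstein handles. This does not affect $H^2(N)$, so the hypotheses persist. Turning the rest upside down, we can now assume $W$ has only handles of index at most 2, and so has connected boundary.

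Choose an open book supporting the contact structure on this boundary, and plumb as in Lemmas~\ref{achiral} and~\ref{binding}. A plumbing amounts to attaching to $N$ a 1-handle at the binding, followed by a canceling 2-handle along a curve in a page with framing $\pm1$ relative to the page. Keep these 1-handles in $N$, as Weinstein handles, and transfer the 2-handles to $W$, where they become additional critical points. It suffices to prove the theorem for the new $W$. We have arranged that $W$ has an achiral Lefschetz fibration over $D^2$ whose boundary open book supports the contact structure, and whose binding is connected and nullhomotopic in $W$. Denote the fiber by $P$ and the (nonseparating) vanishing cycles by $c_i$, so that $\pi=\pi_1(W)$ is the quotient of $\pi_1(P)$ by these.

We will make a sequence of manifolds $W_t$ with boundary $\partial W$. Each comes with an extension of the classifying map $W\to B\pi$ over $W\cup-W_t$, sending the fundamental class to $0\in H_4(\pi)$. For $W_0=W$, use the fold map. At each step we replace one compact piece by another, where the maps on both pieces factor through the same 2-complex. Such a replacement does not change the class in $H_4(\pi)$.

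Let $H$ be a surface of genus 4 with one boundary circle, and let $\Phi=P\cup H$. Attach a copy of $H\times D^2$ to each of $N$ and $W$ along a neighborhood of the binding, obtaining $N_1$ and $L$. The first attachment consists of eight Weinstein 1-handles and a 2-handle as in (E1). So $\omega$ extends over $N_1$, positively on the fibers $\Phi$ of the new boundary. The manifold $L$ is an achiral Lefschetz fibration with closed fiber $\Phi$ and the same boundary bundle. Then $W_1=(H\times D^2)\cup L$ is made from $W$ by replacing a neighborhood $\partial H\times D^3$ of a nullhomotopic circle by $H\times S^2$. We map both pieces to a point of $B\pi$.

Next we remove the critical points, using commutators as in \cite[Section~3]{E04}. Choose disjoint subsurfaces $H_3,H_1\subset H$ of genus 3 and 1, each with one boundary circle. Let $S_i\subset\Phi-H_1$ be a regular neighborhood of the union of $c_i$, $H_3$ and an arc joining them. The mapping class group of $S_i$ rel boundary is perfect, since its genus is 3 (see \cite{Ko}). Thus, the monodromy around the $i$th critical value is a product of commutators supported in $S_i$. Replace the part of $L$ over a small disk around this value by the corresponding bundle over a surface with one boundary circle. Since $\pi_1(S_i)$ maps trivially to $\pi$, we can let the maps on the old and new pieces factor through $\Phi/S_i$. Then, for each curve $e$ in the list consisting of the $c_i$ and a standard basis for $H$, replace a copy of $\Phi\times D^2$ by the product of $\Phi$ with a punctured torus, mapping both through $\Phi$.

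We now have a surface bundle $f\colon L'\to\Sigma$. The base contains disjoint punctured tori $\Sigma_j$ with planar complement. For each $j$, there is a punctured torus $\Phi_j\subset\Phi$ with $\Phi_j\times\Sigma_j\subset L'$, and a nonseparating curve $e_j\subset\Phi_j$ that is trivial in $\pi$. (Over the commutator handles, take $\Phi_j=H_1$. Over the others, take $e_j$ to be the listed curve.) If $\alpha_j,\beta_j$ is a standard basis for $\Sigma_j$ and $e'_j$ is parallel to $e_j$, then the tori $e_j\times\alpha_j$ and $e'_j\times\beta_j$ are disjoint and $\pi_1$-trivial in $B\pi$.

To extend $\omega$ over $L'$, note that $[\omega]+c_1\in H^2(N_1;\R)$ vanishes on $N$, so it is a multiple of the class dual to a disk $\{z\}\times D^2$ with $z\in H_1$. The boundary of this disk bounds the section $\{z\}\times\Sigma$ of $L'$. Also, $c_1$ restricts on $\partial L'$ to the Euler class of the fiber tangent planes, which extends over $L'$. Hence, $\omega$ extends to a closed form $\zeta$, which is symplectic and positive on the fibers near $\partial L'$. We now follow Thurston \cite{Th}. Cover $\Sigma$ by a thin collar and by interior disks, with partition of unity $\rho_a$. Over each disk, choose a 1-form $\theta_a$ for which $\zeta+d\theta_a$ is positive on the fibers, and over the collar set $\theta_a=0$. Then $\eta=\zeta+d\sum(\rho_a\circ f)\theta_a$ is positive on all fibers. Choose compactly supported, closed 1-forms $\delta_j$ on $\inter\Phi_j$ and $\kappa_j$ on $\inter\Sigma_j$, pointwise positive on $e_j,e'_j$ and on $\alpha_j,\beta_j$, respectively. Adding a large multiple of $\sum\delta_j\wedge\kappa_j$ makes $\eta$ nondegenerate on our tori without changing it on the fibers. Finally, add a large multiple of $f^*\sigma$, where $\sigma\ge0$ is a 2-form on $\Sigma$ that vanishes near $\partial\Sigma$ and is positive outside a thin collar. The result is a symplectic extension of $\omega$ in which the tori are symplectic.

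Let $W'$ be made from $(H\times D^2)\cup L'$ by symplectic sum with a rational elliptic surface along each torus, as in \cite{G95}. Each sum replaces a neighborhood of a torus by a simply connected piece, and we map both to a point of $B\pi$. The sums kill the generators of $\pi_1(\Sigma)$ and $\pi_1(H)$, as well as the $c_i$. So $\pi_1(P)\to\pi_1(W')$ is onto and kills the $c_i$, showing that $\pi_1(W')\to\pi$ is an isomorphism.

Sum $W$ and $W'$ with copies of $\CP^2$ and $\overline{\CP^2}$ so that they have equal signatures and Euler characteristics, and nonspin universal covers. Both then have normal 1-type $B\pi\times BSO$, and their union vanishes in $\Omega_4(B\pi)\cong\Z\oplus H_4(\pi)$. Kreck's theorem \cite[Theorem~2]{Kr} says that under these conditions, the identity on the boundary extends to a diffeomorphism after sums with $S^2\times S^2$. Each such summand becomes $\CP^2\#\overline{\CP^2}$ in the presence of $\CP^2$.
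\end{proof}

\subsection{The exterior of a surface}
Let $F_0$ be as in Theorem~\ref{tighten}, and write $E=E(F_0)$. Circles $\{z\}\times S^1$ will always carry the product framing.

\begin{prop}\label{ext}
There is a 4-manifold $V\supset E_\infty$, with compact boundary components $\partial_jV$ contained in disjoint, compact, connected submanifolds $U_j$, and a family of disjoint, properly embedded disks $b_i\subset V$, as follows. Each $U_j$ meets $E_\infty$ in a patch $D_j\times S^1$ disjoint from the gadgets.
\begin{itemize}
\item[(a)] The exterior $Z$ of the disks is symplectic and is exhausted by compact submanifolds with convex boundary. The core tori lie in $Z$ and have zero area.
\item[(b)] Each $b_i$ lies in $E_\infty\cup\bigcup U_j$ and misses the gadgets. It meets $\bigcup U_j$ in a collar of $\partial b_i$ and finitely many interior disks. Each circle of $b_i\cap(D_j\times S^1)$ is nullhomotopic in $D_j\times S^1$.
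\item[(c)] There is a disk $d_j\subset D_j$ meeting $\partial D_j$ in an arc, and a product $d_j\times S^1\times I\subset U_j\cap Z$, called the {\em tab}, running from $d_j\times S^1$ to $\partial_jV$. The core of its far end is Legendrian with twisting 0. With the tab removed, $\pi_1(\partial_jV)\to\pi_1(U_j)$ is onto.
\end{itemize}
\end{prop}

\begin{proof}
Cut $X$ into compact, connected blocks along closed hypersurfaces that are transverse to $F_0$ and miss the gadgets and their disks. Since $F_0$ is connected and approaches every end, we can arrange that it meets every block. The hypersurfaces cut $F_0$ into compact, connected pieces $F_j$. Span each circle of intersection by an abstract disk. Fill each closed surface made from $F_j$ and its disks with a handlebody, from which we remove a small ball. Gluing these along the disks gives a 3-manifold $\HH$. Let $V_0=E_\infty\cup(\HH\times S^1)$. Each hypersurface closes up in $V_0$ using the disks times $S^1$. We call the resulting components {\em cuts}, and include as a cut a parallel copy of each boundary component $S^2\times S^1$.

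In each $F_j$, choose a connected graph with one edge ending on each boundary circle, whose complement in $\inter F_j$ is an open disk. Make these match across the circles. Include the center of each gadget disk as a vertex, and include one additional vertex $w_j$ of valence one. From $w_j$, run another edge through the handlebody to the removed ball. Call the resulting graph $G$. The complex $G\times S^1$ crosses each cut $Y$ in a framed link $\mu$, and we can take a tubular neighborhood of $\mu$ to contain the spanning disks times $S^1$.

Give a neighborhood $S^1\times B^3$ of each vertex circle its invariant Stein structure, extended over the gadgets by Lemma~\ref{gadget}(b). Extend along the edges by an $S^1$-invariant almost-complex structure for which each $\mu$ is tangent to the complex tangencies of its cut. On a neighborhood of $G\times S^1$ and the gadgets, we now have a structure $J$ with $c_1=0$. We claim that $J$ extends over $V_0$ minus a discrete set. Every oriented 4-manifold is spin$^c$ \cite[Section~5.7]{GS}. Restrict such a structure from $X$ to the complement of the core tori in $E$. It has $c_1=0$ on $F_0\times S^1$ and on the boundary 3-tori, so it extends over $\HH\times S^1$ and the $\infty$-fillings with $c_1=0$ there. On our neighborhood, $H^2$ is torsion-free, and $H_2$ is generated by cycles that are nullhomologous in $X$ (Lemma~\ref{gadget}(b)). So the extension agrees there with the spin$^c$ structure of $J$, which proves the claim.

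Next we make each cut $Y$ convex from both sides. Homotope its complex tangencies, rel $\mu$, to a contact structure \cite{E89}. Then $\mu$ is Legendrian with twisting 0. Choose a supporting open book with $\mu$ on a page, as in Lemma~\ref{binding}. Its plane field is homotopic rel $\mu$ to the contact structure, since both are transverse to a Reeb field. Surger $V_0$ along the binding, using the page framing. A collar of $Y$ is replaced by the double of the trace of the corresponding surgery on $Y$. Its middle level is a surface bundle $Y'$ of fiber genus at least 2, with each component of $\mu$ a nonseparating curve on a fiber. The product complex structure on the 2-handle extends $J$ over the lower trace, with the fibers of $Y'$ complex, and what remains of the surgery is a 4-cell. Thus, $J$ extends away from a point. For a cut parallel to the boundary, discard everything beyond a collar of $Y'$. For the other cuts, the surgery is a connected sum with an $S^2$-bundle over $S^2$, performed in $E_\infty$ away from its boundary and the gadgets.

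On $Y'\times[-1,1]$, take the symplectic form $\sigma+d(t\,d\theta)$, where $\theta$ is the bundle projection and $\sigma$ is a closed form, positive on the fibers, in the class $-c_1$ \cite{Th}. Move the components $\mu_a$ of $\mu$ into distinct fibers $\theta=\theta_a$. Let $\delta_a$ be a closed 1-form on the fiber that is positive along $\mu_a$. Let $g_a(\theta)$ be supported near $\theta_a$, with a simple zero there. For small $\epsilon$, the form $d\theta+\epsilon\sum g_a\delta_a$ defines a foliation on which $\sigma$ is positive, with hyperbolic holonomy along each $\mu_a$. By Eliashberg--Thurston \cite{ET}, this foliation can be $C^0$-approximated by both positive and negative contact structures. These make both boundary components convex. On a thin vertical annulus around $\mu_a$, their characteristic foliations are transverse to the vertical segments and point the same way (both in or both out) along the two boundary circles. Hence, they have closed leaves. These are Legendrian copies of $\mu_a$, with twisting 0 and rotation number 0 in the invariant trivialization.

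Let $N$ be the union of these collars with a neighborhood of $G\times S^1$ and the gadgets. The edges of $G$ give thickened annuli joining Legendrian circles of twisting 0. By Lemmas~\ref{handles} and~\ref{gadget}(b), $N$ is symplectic with convex boundary, and we can arrange $[\omega]=-c_1$ on the part built in each block. All rotation numbers involved vanish, so the canonical spin$^c$ structure is that of $J$. The core tori have zero area since $c_1$ vanishes on them. The complement of $\inter N$ has one compact, connected component $W$ for each block of $X$, and these satisfy the hypotheses of Theorem~\ref{model}.

Before applying that theorem, we simplify the part of $W$ outside $E_\infty$. It has a component $R_j$ for each $F_j$ in the block. The boundary of $R_j$ consists of a part in $\partial N$ and a solid torus in $\partial E_\infty$, which we call its {\em front}. Projection to $S^1$ induces a retraction of $\pi_1(R_j)$ onto the fundamental group of the front. Build $R_j$ from its front using handles of index 1, 2 and 3, choosing the loops determined by the 1-handles to lie in the kernel of the retraction. Surger these loops. This trades the 1-handles for 2-handles, and the spin$^c$ structure extends. The front now includes into $R_j$ by a $\pi_1$-isomorphism, so all 2-handles are attached along nullhomotopic curves.

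Now apply Theorem~\ref{model} to every $W$, performing the sum with $A$ in some $R_j$. Let $V$ be the resulting stabilized manifold. Also enlarge each $R_j$, as needed, by boundary sums with the punctured $S^2$-bundles created in $E_\infty$, so that what remains is again a copy of $E_\infty$. These operations only add 2-handles along trivial curves in the fronts. The summands $A'$ give disjoint spheres of square $\pm1$ in $V-N$. Blowing these down produces a symplectic manifold containing $N$, which is exhausted by compact pieces bounded by convex sides of the collars.

Dually, each $R_j$ is a regular neighborhood of a relative 2-complex attached to $N$. Make the spheres transverse to these complexes, and shrink the $R_j$ accordingly. Each sphere then meets each $R_j$ in parallel copies of the cores of 2-handles attached to the front. Push a finger of each sphere along an arc, crossing one front once and avoiding $G\times S^1$, until it leaves $V$ through a boundary component in the same block. This gives the disks $b_i$. Deleting such a disk is the same as blowing down the sphere, so (a) and (b) hold.

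Finally, let $d_j$ be the disk around $w_j$, and let the tab be a neighborhood of the last edge at $w_j$, times $S^1$. Let $U_j$ be the union of $R_j$, the tab and the collar containing $\partial_jV$, so that $D_j\times S^1$ is the union of the front with $d_j\times S^1$. The group $\pi_1(R_j)\cong\Z$ is generated by a circle parallel to $\mu$ on that collar. Van Kampen's theorem gives (c).
\end{proof}

\section{Returning to the given manifold}\label{Return}

We now prove Theorem~\ref{tighten}. Every step takes place away from the gadgets. We use $E_\infty$ when embedding in symplectic manifolds, and the corresponding constructions in $E$ when building the new pair.

\subsection{Walls}
The surfaces $b_i\cap E$ may join parts of $\partial E$ along essential paths. Our first task is to cut these paths. Write $V=Z\cup\bigcup(D^2\times b_i)$, viewing each $D^2\times b_i$ as a 2-handle attached to $Z$. For each interior disk $x$ of $b_i\cap U_j$, choose a slightly larger disk $x^+\subset b_i$. Apply Lemma~\ref{cork} with $h=D^2\times x^+$ and $h_0=D^2\times x$, obtaining $K_x$ and $K'_x$. A thin outer collar of the frontier of $K_x$ in $h$ lies in $E$, and we call it a {\em wall}. Let $Y_0$ be the union of $E_\infty\cap Z$ with the walls. Let $Z_0$ be made from $Z$ by attaching the manifolds $K'_x$ and their walls. Then $Y_0\subset Z_0$, and $Z_0$ is symplectic as in Proposition~\ref{ext}(a).

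We refer to the closures of the components of $E_\infty-Y_0$ as {\em chambers}. There is one inside each wall and one more for each $b_i$. Each chamber meets $\partial E$ in a single solid torus, lying in some $D_j\times S^1$, and we say it {\em belongs to} $j$. It lies in $D^2\times(b_i\cap E)$, whose fundamental group is normally generated by boundary circles. So by Proposition~\ref{ext}(b), every loop in a chamber is nullhomotopic in $E$, away from the gadgets.

To attach handles to $Y_0$ inside a symplectic manifold, we must lead their attaching circles to the convex boundary.

\begin{lem}\label{route}
Let $U$ be a compact, connected 4-manifold and let $\partial_+\subset\partial U$ be a connected, codimension-0 submanifold whose fundamental group normally generates $\pi_1(U)$. Then the components of any link in $\partial U$ bound disjoint planar surfaces in $U$ whose remaining boundary circles are nonempty and lie in $\partial_+$. The hypothesis is preserved by deleting a tubular neighborhood of any properly embedded surface whose components all reach $\partial_+$.
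\end{lem}

\begin{proof}
The hypothesis gives maps of such planar surfaces, which we make into generic immersions. At a double point, choose an arc in one sheet leading to $\partial_+$ and avoiding the other double points. Replace a small disk of the other sheet by the normal circle bundle over this arc. This trades the double point for a new boundary circle in $\partial_+$. For the last sentence, the kernel of the map induced by including the complement is normally generated by meridians, and these are conjugate into $\partial_+$.
\end{proof}

Add the tabs to $Y_0$, which does not change its diffeomorphism type. Add an outer collar to $Z_0$, extending the tabs across it. Let $U'_j\subset Z_0$ be made from $U_j$ by deleting the tab and the handles $D^2\times b_i$, inserting the $K'_x$ with $x\subset U_j$, and adding the outer collar of the corresponding boundary component (minus the tab). These regions are disjoint. The frontiers of the chambers belonging to $j$ all face $U'_j$, as does the rest of $D_j\times S^1$ outside the end of the tab. Moreover, $U'_j$ satisfies the hypothesis of Lemma~\ref{route} with $\partial_+=U'_j\cap\partial Z_0$. Indeed, replacing $D^2\times x$ by the simply connected $K'_x$ does not change the fundamental group of $U_j$, and the remaining pieces of the $b_i$ are annuli reaching $\partial_jV$.

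We will repeatedly do the following. Use Lemma~\ref{route} to extend the current submanifold by thickened planar surfaces to the convex boundary. Attach the same Weinstein handles to it and to the symplectic manifold. Then add an outer collar, again extending the tabs. By Lemma~\ref{route} and van Kampen's theorem, the updated $U'_j$ still satisfies the hypothesis.

\subsection{Fingers}
Extend the disks $D_j$ to disjoint half-strips running to infinity in $F_0$, leaving $D_j$ away from $d_j$ and avoiding the gadget disks. Let $\tilde F$ be the closure of their complement, and let $\tilde X=E\cup(\tilde F\times D^2)$. We have deleted neighborhoods of rays in $F_0$, so the interior of $(\tilde X,\tilde F)$ is diffeomorphic to $(X,F_0)$.

Build each chamber on its frontier using handles of index 1, 2 and 3, and let $X_1$ be $\tilde X$ with the 3-handles removed. Equivalently, we drill out arcs. Both ends of each arc lie on the one solid torus of its chamber, so the arc is homotopic rel ends into $\partial\tilde X$, away from $\tilde F$ and the gadgets. Homotopy implies isotopy for arcs in a 4-manifold, so the drilled arcs are boundary parallel in the complement of $\tilde F$ and the gadgets. Let $\delta_l\subset X_1$ be disjoint disks exhibiting this. The exterior of $\tilde F$ in $X_1$ is $Y_0$ with 1- and 2-handles attached.

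Lead the feet of the 1-handles to the convex boundary along arcs, and attach them there as Weinstein handles. Apply Lemma~\ref{route} to the attaching circles of the 2-handles. This decomposes each 2-handle into a thickened planar surface, embedded in $U'_j$, and finitely many subhandles attached along framed knots $\kappa$ in the convex boundary. Make these knots Legendrian, away from the end of the tab. For each $\kappa$, choose $m\ge1$ so that its twisting is at least $1-2m$.

Now take $2m$ parallel cocores of this subhandle, grouped in $m$ adjacent pairs. They are properly embedded disks in $X_1$. In a collar added to $\partial X_1$, join the two disks of each pair by a short band, obtaining a boundary-parallel disk. Join this disk by a long band to $\partial\tilde F\cap d_j$, avoiding the region of parallelism. Doing this for all subhandles gives a surface $F_2$ that is isotopic to $\tilde F$, by an isotopy that is allowed to move the boundary. Slide each short band along the long one, so that each cocore is banded directly to $\partial\tilde F\cap d_j$. As usual \cite[Section~6.2]{GS}, the part of the collar near each band is a 1-handle containing the band, together with a canceling 2-handle disjoint from it. Let $X_2^*$ be $X_1$ with these handles attached. Then $(X_2^*,F_2)$ is diffeomorphic to $(X_1,\tilde F)$.

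Consider the exterior of $F_2$ before the canceling 2-handles are attached. A subhandle with $2m$ cocores removed is a thickened planar surface. Each 1-handle with its band removed is a thickened annulus, joining a meridian of one cocore to a circle $\{z\}\times S^1$ in $d_j\times S^1$. Together these form $\Pi\times D^2$, where $\Pi$ is planar with $\chi(\Pi)=1-2m$, attached along $\kappa$ and $2m$ such circles. At the end of the tab, we can take these circles to be parallel Legendrian knots of twisting 0. So by Lemma~\ref{handles}(b), the attachment can be made by Weinstein handles.

The markers can be attached in the same way. Choose their patches in $\tilde F\times S^1$ next to a free part of $\partial d_1$, and slide them into the tab. The positive Legendrian Whitehead double of a knot with twisting 0 has twisting 1. Stabilizing once and repeating, we realize $k$ with twisting 1. Its meridian has a representative with twisting 1 relative to the framing $-2$. So both handles of each marker are Weinstein.

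It remains to attach the canceling 2-handles. Apply Lemma~\ref{route} once more to their attaching circles. Replace each resulting subhandle by a Casson handle given by Lemma~\ref{handles}(c). This turns each canceling 2-handle into a Casson cap, and turns $X_2^*$ into a manifold $X_2\supset F_2$.

Let $\hat E(F_2)$ be formed using the interior of $(X_2,F_2)$. We have embedded $\hat E(F_2)_\infty$ in a manifold made from $Z_0$ by attaching Weinstein handles to its boundary components. Any compact subset involves only finitely many of these handles, and so lies in a compact symplectic manifold with convex boundary. By (E2), it lies in a closed symplectic manifold. The form has not been changed near the core tori. Thus, $F_2$ has the embedding property required by Theorem~\ref{tighten}. So does any open subpair containing the gadgets and the patches of the markers.

\subsection{Identifying the pair}
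The diffeomorphism $(X_1,\tilde F)\approx(X_2^*,F_2)$ carries the disks $\delta_l$ to disks $\delta'_l$ that miss $F_2$ and the gadgets. Each canceling pair of handles is a 4-ball attached along a 3-ball. The free part of its boundary is a neighborhood of the two edges of the band and an arc joining them. By general position, we can isotope the circles $\partial\delta'_l$ off of these balls in the complement of $\partial F_2$.

By (C1), the pair $(X_2,F_2)$ is homeomorphic to $(X_2^*,F_2)$ with part of the boundary of the canceling 2-handles removed, by a map that is the identity elsewhere. So we can view the $\delta'_l$ as locally flat disks in $X_2$ that are smooth near their boundaries. Use (C2) to isotope each, away from $F_2$ and the gadgets, to a disk $\delta''_l$ that is smooth except at one boundary point. Let
$$X'=\inter X_2-\bigcup\delta''_l,\qquad F'=F_2\cap X'.$$
This is an open subpair as above. By construction, it is homeomorphic to the interior of $(X_1-\bigcup\delta_l,\tilde F)$. The latter is diffeomorphic to the interior of $(\tilde X,\tilde F)$, and hence to $(X,F_0)$. All of these identifications preserve orientations and are the identity near the gadgets and their disks.

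Finally, we identify the smooth manifold $X'$. By Lemma~\ref{cap}, $\inter X_2$ is diffeomorphic to $\inter X_1$ by a map that is the identity near the circles $\partial\delta''_l$. So we can regard the $\delta''_l$ as disks in $X_1$, each smooth except at one boundary point. Now that we are ignoring the surface, their boundary link is isotopic in $\partial X_1$ to $\bigcup\partial\delta_l$. After an ambient isotopy, each boundary circle runs once along the corresponding drilled tube, misses the other tubes, and has its singular point off of the tube. The interior of $X_1$ is $\inter\tilde X$ with a family of proper lines deleted. In $\inter\tilde X$, the union of the $l$th line with $\inter\delta''_l$ is therefore a smooth, properly embedded half-plane, since the singular point lies on $\partial\tilde X$. Thus, $X'$ is made from $\inter\tilde X\approx X$ by deleting disjoint half-planes, so it is diffeomorphic to $X$. Carrying $F'$ into $X$ by this diffeomorphism completes the proof of Theorem~\ref{tighten}. \qed

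\section{Open questions}\label{Questions}

Our proof uses the product structure of $\partial E(F)$, both to close up the exterior and to control the circles $\{z\}\times S^1$. It also needs the surface to be present in every block, as a source of fingers.

\begin{ques}
Does Theorem~\ref{main} hold for nonorientable surfaces, or when $F$ misses some ends of $X$?
\end{ques}

The surfaces $F_S$ are distinguished by their exteriors with markers attached, whereas \cite{G} mainly uses branched covers.

\begin{ques}
Can the surfaces $F_S\subset\R^4$ always be chosen to have mutually nondiffeomorphic double branched covers?
\end{ques}

Our construction is far from explicit, since it relies on Kreck's theorem and on Freedman's disks. It is also unclear whether the sets of primes can be made to record the order of \cite{G} exactly.

\begin{ques}
Can the family be chosen so that $F_S$ embeds in $F_T$ whenever $S\subset T$? Can some member that is $p$-tight for one prime but not another be drawn as a level diagram?
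\end{ques}

\begin{thebibliography}{MMS}
\bibitem[AM1]{AM1} S.~Akbulut and R.~Matveyev, {\em Exotic structures and adjunction inequality}, Turkish J. Math. 21 (1997), 47--53.
\bibitem[AM2]{AM2} S.~Akbulut and R.~Matveyev, {\em A convex decomposition theorem for 4-manifolds}, Internat. Math. Res. Notices (1998), 371--381.
\bibitem[Eli]{Eli} S.~Eli, {\em Irreducible proper 2-knots from exotic open 2-handles}, arXiv:2607.19481.
\bibitem[E89]{E89} Y.~Eliashberg, {\em Classification of overtwisted contact structures on 3-manifolds}, Invent. Math. 98 (1989), 623--637.
\bibitem[E04]{E04} Y.~Eliashberg, {\em A few remarks about symplectic filling}, Geom. Topol. 8 (2004), 277--293.
\bibitem[ET]{ET} Y.~Eliashberg and W.~Thurston, {\em Confoliations}, Univ. Lecture Ser. 13, Amer. Math. Soc., 1998.
\bibitem[Et]{Et} J.~Etnyre, {\em Lectures on open book decompositions and contact structures}, Clay Math. Proc. 5 (2006), 103--141.
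\bibitem[EF]{EF} J.~Etnyre and T.~Fuller, {\em Realizing 4-manifolds as achiral Lefschetz fibrations}, Int. Math. Res. Not. (2006); arXiv:math/0510008.
\bibitem[FP]{FP} J.~Fine and D.~Panov, {\em Symplectic domination}, Bull. Lond. Math. Soc. 53 (2021), 100--103.
\bibitem[FPS]{FPS} R.~Fintushel, B.~D.~Park and R.~Stern, {\em Reverse engineering small 4-manifolds}, Algebr. Geom. Topol. 7 (2007), 2103--2116.
\bibitem[FS]{FS} R.~Fintushel and R.~Stern, {\em Immersed spheres in 4-manifolds and the immersed Thom conjecture}, Turkish J. Math. 19 (1995), 145--157.
\bibitem[F]{F} M.~Freedman, {\em The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982), 357--453.
\bibitem[Gi]{Gi} E.~Giroux, {\em G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM (Beijing, 2002), Vol.~II, 405--414.
\bibitem[GG]{GG} E.~Giroux and N.~Goodman, {\em On the stable equivalence of open books in three-manifolds}, Geom. Topol. 10 (2006), 97--114.
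\bibitem[G95]{G95} R.~Gompf, {\em A new construction of symplectic manifolds}, Ann. of Math. 142 (1995), 527--595.
\bibitem[G98]{G98} R.~Gompf, {\em Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998), 619--693.
\bibitem[G]{G} R.~Gompf, {\em Topologically trivial proper 2-knots}, arXiv:2112.06051.
\bibitem[GS]{GS} R.~Gompf and A.~Stipsicz, {\em 4-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.
\bibitem[H]{H} K.~Hayden, {\em Corks, covers, and complex curves}, arXiv:2107.06856.
\bibitem[Ko]{Ko} M.~Korkmaz, {\em Low-dimensional homology groups of mapping class groups: a survey}, Turkish J. Math. 26 (2002), 101--114.
\bibitem[Kr]{Kr} M.~Kreck, {\em Surgery and duality}, Ann. of Math. 149 (1999), 707--754.
\bibitem[MMS]{MMS} J.~Morgan, T.~Mrowka and Z.~Szab\'o, {\em Product formulas along $T^3$ for Seiberg--Witten invariants}, Math. Res. Lett. 4 (1997), 915--929.
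\bibitem[Q]{Q} F.~Quinn, {\em Ends of maps. III. Dimensions 4 and 5}, J. Differential Geom. 17 (1982), 503--521.
\bibitem[Ta]{Ta} C.~Taubes, {\em The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994), 809--822; {\em More constraints on symplectic forms from Seiberg--Witten invariants}, ibid. 2 (1995), 9--13.
\bibitem[Te]{Te} Y.~Teng, {\em Khovanov homology and exotic planes}, preprint, 2025.
\bibitem[Th]{Th} W.~Thurston, {\em Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. 55 (1976), 467--468.
\bibitem[W]{W} A.~Weinstein, {\em Contact surgery and symplectic handlebodies}, Hokkaido Math. J. 20 (1991), 241--251.
\end{thebibliography}

\end{document}
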